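\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbf P}}
\def\E{{\mathbf E}}
\def\eps{\varepsilon}
\def\Ed{{\mathcal E}}
\def\M{{\mathcal M}}
\def\half{\tfrac12}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{df}{Definition}[section]
\allowdisplaybreaks

\title{Glauber dynamics of the McCoy--Wu model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The McCoy--Wu model is the Ising model on $\Z^2$ whose couplings are constant along each column and i.i.d.\ from one column to the next. We study its Glauber dynamics on an $L\times L$ box with free boundary conditions. The vertical and horizontal couplings $K$ and $J$ are bounded away from $0$ and $\infty$, and $\rho=e^{2K}\tanh J$ takes values on both sides of $1$. At the critical point $\E[\ln\rho]=0$, we prove that the relaxation and mixing times are almost surely $L^{(1+o(1))\ln L}$, whatever the law of the disorder. Thus arbitrarily weak columnar disorder destroys the polynomial mixing of the critical planar Ising model. We also treat both Griffiths phases. If $\E[\ln\rho]<0$, the relaxation time is $L^{1/\kappa+\min(1,1/\kappa)+o(1)}$, where $\E[\rho^\kappa]=1$. If $\E[\ln\rho]>0$, its logarithm is of order $L^{\kappa/(1+\kappa)}(\ln L)^{1/(1+\kappa)}$, where $\E[\rho^{-\kappa}]=1$.
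\end{abstract}

\section{Introduction and results}

Here is the simplest instance of the model. Give coupling $\beta$ to every horizontal edge of $\Z^2$. For each column toss a fair coin, and according to the outcome give coupling $\beta$ or $2\beta$ to all the vertical edges of that column. If $e^{2\beta}\tanh\beta<1<e^{4\beta}\tanh\beta$, a wide band of strong columns is at low temperature, while a wide band of weak columns is at high temperature. Bands of both kinds occur in a large box. We ask how long the spins need to reach equilibrium when they are updated one at a time.

In general, the environment is a sequence $\omega=(K_x,J_x)_{x\in\Z}$ with law $\P$ and expectation $\E$. The edge from $(x,y)$ to $(x,y+1)$ has coupling $K_x$, and the edge from $(x,y)$ to $(x+1,y)$ has coupling $J_x$. The inverse temperature is included in the couplings. Writing $J_{uv}$ for the coupling of an edge $uv$, the Ising measure on a finite set $\Lambda\subset\Z^2$ with field $h\in\R^\Lambda$ is
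\[
\mu^h_\Lambda(\sigma)\propto\exp\Big(\sum_{uv\subset\Lambda}J_{uv}\sigma_u\sigma_v+\sum_{v\in\Lambda}h_v\sigma_v\Big),\qquad\sigma\in\{-1,1\}^\Lambda .
\]
In the Glauber dynamics each spin is resampled at rate $1$ from its conditional law given the others. For $\mu=\mu^h_\Lambda$, let $\Var_U$ be the conditional variance given the spins outside $U$. The relaxation time, or inverse spectral gap, is
\[
\sup_{f\text{ nonconstant}}\frac{\Var_\mu f}{\Ed(f)},\qquad\text{where }\Ed(f)=\sum_{v\in\Lambda}\mu[\Var_vf].
\]
Let $T_L$ be the relaxation time for $\Lambda_L=\{1,\dots,L\}^2$ and $h=0$, and let $T_L^{\rm mix}$ be the corresponding mixing time in total variation.

The model was introduced by McCoy and Wu~\cite{MW}. Fisher~\cite{F} analysed it by strong disorder renormalization, and it is the basic example of a critical point of infinite randomness. See Comets, Giacomin and Greenblatt~\cite{CGG} for a mathematical discussion, and Vojta~\cite{V} for a survey of rare region effects. Such critical points are expected to have very slow dynamics; Mohan, Narayanan and Vojta~\cite{MNV} give nonrigorous predictions of this kind for a layered Heisenberg magnet.

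Without disorder, $T_L$ is bounded at high temperature (see~\cite{M}), polynomial at the critical point by a theorem of Lubetzky and Sly~\cite{LS}, and exponential in $L$ at low temperature~\cite{CGMS}. Ganguly and Gheissari~\cite{GG} recently proved that plus boundary conditions give polynomial mixing at low temperature. For disorder that is independent from place to place, dynamics in the Griffiths phase was studied by Cesi, Maes and Martinelli~\cite{CMM} and by El Alaoui, Eldan, Gheissari and Piana~\cite{EEGP}. These results do not cover defects that run through the whole box. For the McCoy--Wu model under the conditions below, we know of no earlier upper bound better than the general one, $T_L\le e^{CL}$, and of no earlier superpolynomial lower bound at the critical point.

Put $\rho_x=e^{2K_x}\tanh J_x$. For constant couplings, $\rho=1$ is Onsager's critical line. Our assumptions are:
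\begin{itemize}
\item[(i)] the pairs $(K_x,J_x)$, $x\in\Z$, are i.i.d.;
\item[(ii)] $K_0,J_0\in[\delta,1/\delta]$ for some $\delta>0$;
\item[(iii)] $\P[\rho_0>1]>0$ and $\P[\rho_0<1]>0$.
\end{itemize}
The critical point identified by McCoy and Wu is $\E[\ln\rho_0]=0$. There, condition (iii) only says that $\rho_0$ is not constant. Off the critical point, (iii) describes the two Griffiths phases. By convexity there is then a unique $\kappa>0$ with
\[
\E[\rho_0^{\kappa}]=1\ \text{ if }\E[\ln\rho_0]<0,\qquad\E[\rho_0^{-\kappa}]=1\ \text{ if }\E[\ln\rho_0]>0 .
\]

\begin{theo}\label{main}
Assume (i)--(iii). The following statements hold $\P$-a.s.
\begin{itemize}
\item[(a)] If $\E[\ln\rho_0]=0$, then
\[
\lim_{L\to\infty}\frac{\ln T_L}{(\ln L)^2}=1 .
\]
\item[(b)] If $\E[\ln\rho_0]<0$, then
\[
\lim_{L\to\infty}\frac{\ln T_L}{\ln L}=\frac1\kappa+\min\Big(1,\frac1\kappa\Big).
\]
\item[(c)] If $\E[\ln\rho_0]>0$, there are constants $c,C>0$, depending only on $\P$, such that for all large $L$
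\[
c\le\frac{\ln T_L}{L^{\kappa/(1+\kappa)}(\ln L)^{1/(1+\kappa)}}\le C .
\]
\end{itemize}
Statements (a) and (c) also hold for $T_L^{\rm mix}$.
\end{theo}

The last sentence follows from the standard bounds $cT_L\le T_L^{\rm mix}\le CL^2T_L$, see~\cite{LP}. In case (b) these bounds show that $T^{\rm mix}_L$ is polynomial, but they do not give its exponent. The limit in (a) does not depend on $\P$, while the exponent in (b) diverges as $\kappa\to0$.

The picture behind (a) is the following. To reverse the spins in a band of columns, an interface has to cross the band. Its cost is the rise across the band of the random walk with steps $\ln\rho_x$. A fall of this walk by $\ln L$ splits the box into two almost independent parts. The rise between two such falls is roughly exponential with mean $\ln L$, and the largest of $L^{1-o(1)}$ such rises is about $(\ln L)^2$.

\section{Notations and auxiliary results}

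The constants $C_0$ and $C_1$ keep their values throughout, whereas $C,c>0$ may change from line to line. In this section the environment is fixed and satisfies (ii), we take $L\ge2$, and constants depend only on $\delta$ unless indicated. Intervals are subsets of $\Z$, and $|I|$ is the number of points of $I$.

The potential is defined by $V(0)=0$ and $V(x)-V(x-1)=\ln\rho_x$. Fix $B=B(\delta)>0$ with $|\ln\rho_x|\le B$. For $I=[a,b]$ put
\begin{align}
D(I)&=\max_{a\le i\le j\le b}\big(V(i)-V(j)\big),\nonumber\\
R(I)&=V(b)-V(a)+D(I)\nonumber\\
&=\max_{a\le i\le j\le b}\big[(V(i)-V(a))+(V(b)-V(j))\big],\label{defR}\\
\xi_\pm(I)&=\max_{x\in I}\Big(\sum_{i=a}^xe^{\pm(V(x)-V(i))}+\sum_{j=x}^be^{\pm(V(j)-V(x))}\Big).\nonumber
\end{align}
Note that $\xi_-(I)\le2|I|e^{D(I)}$. A partition $\Pi$ of $I$ is a sequence $a=x_0<\dots<x_N=b$. Its parts are $I_j=[x_{j-1},x_j]$, and its cost is
\[
H(\Pi)=\sum_{j=1}^N\big(R(I_j)+C_0\ln|I_j|\big),
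\]
where $C_0=C_0(\delta)$ is taken large enough in Propositions~\ref{rows} and~\ref{flip}. Let $H_w(I)$ be the cost of the partition $a,a+w,a+2w,\dots,b$, whose last part may be shorter. By \eqref{defR}, $R$ is nonnegative and subadditive over partitions, so $R(I)\le H_w(I)$.

Let $T(\Lambda)$ be the relaxation time of $\mu^0_\Lambda$, and let $T^*(\Lambda)$ be the supremum over $h$ of the relaxation time of $\mu_\Lambda^h$. Put $T^*(\emptyset)=1$. For an interval $I$ we write $T(I)$ and $T^*(I)$ for $T(I\times[1,L])$ and $T^*(I\times[1,L])$. Sending fields to infinity shows that $T^*$ is nondecreasing in $\Lambda$. By tensorization, $T^*(\Lambda)$ is the maximum of $T^*$ over the connected components of $\Lambda$. Since boundary conditions act as fields,
\begin{equation}\label{block}
\mu[\Var_Uf]\le T^*(U)\sum_{v\in U}\mu[\Var_vf].
\end{equation}
In particular, if $\M\subset\Lambda$ is a set of \emph{marked} sites and $\bar f=\mu[f\mid\sigma_\M]$, then
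\begin{equation}\label{total}
\Var_\mu f\le\Var_\mu\bar f+T^*(\Lambda\setminus\M)\,\Ed(f).
\end{equation}
We write $\sigma^v$ for $\sigma$ with the spin at $v$ reversed, and $\nabla_vf(\sigma)=f(\sigma^v)-f(\sigma)$.

Brackets $\langle\cdot\rangle$ denote expectations in zero field, and $\sigma_S=\prod_{v\in S}\sigma_v$. We use four known facts about ferromagnetic Ising models on finite graphs.
\begin{itemize}
\item Griffiths' inequalities: $\langle\sigma_S\rangle$ is nonnegative and nondecreasing in the couplings, and $\langle\sigma_S\sigma_{S'}\rangle\ge\langle\sigma_S\rangle\langle\sigma_{S'}\rangle$.
\item The FKG inequality and the inequality of Ding, Song and Sun \cite[Corollary~1.3]{DSS}: for every field $h$,
\begin{equation}\label{dss}
0\le\Cov_{\mu^h}(\sigma_u,\sigma_v)\le\langle\sigma_u\sigma_v\rangle .
\end{equation}
\item The inequality of Messager and Miracle-Sol\'e~\cite{MMS}: suppose that a nearest neighbour model in $\Z^2$ is invariant under the reflection $v\mapsto\bar v$ in a horizontal line. If $u$ and $v$ are on the same side of that line, then $\langle\sigma_u\sigma_{\bar v}\rangle\le\langle\sigma_u\sigma_v\rangle$.
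\item The switching lemma for nested graphs \cite[Lemma~2.2]{ADS}. A sourceless current is a family $(n_e)$ of nonnegative integers with even sum at each vertex, drawn with weight $\prod_eJ_e^{n_e}/n_e!$. Let $n$ and $n'$ be independent sourceless currents on $G$ and on a subgraph $G'$. Then $u,v\in G'$ are joined in $G'$ by edges with $n_e+n'_e>0$ with probability $\langle\sigma_u\sigma_v\rangle_G\langle\sigma_u\sigma_v\rangle_{G'}$. Hence
\begin{equation}\label{switch}
{\rm Prob}[u\text{ and }v\text{ are joined in }G'\text{ by edges with }n_e>0]\le\langle\sigma_u\sigma_v\rangle_{G'} .
\end{equation}
\end{itemize}

\subsection{Correlations in a strip}

Let $\langle\cdot\rangle_I$ be the state on $I\times\Z$ with free sides, obtained as the limit of finite boxes. For $i\le j$ put
\[
\Phi(i,j)=\prod_{x=i}^je^{2K_x}\prod_{x=i}^{j-1}\tanh J_x .
\]
Then $c\le\Phi(i,j)e^{-(V(j)-V(i))}\le C$. The next proposition is proved by the free fermion method of Kaufman~\cite{Ka}. Related formulas and gap estimates for the quantum Ising chain appear in~\cite{IR,J}.

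\begin{prop}\label{strip}
For $I=[a,b]$, $x,x'\in I$ and $y\in\Z$,
\[
\langle\sigma_{x,0}\sigma_{x',y}\rangle_I\le e^{-c|y|/\xi_+(I)},\qquad\sum_{y'\in\Z}\langle\sigma_{a,0}\sigma_{b,y'}\rangle_I=\Phi(a,b).
\]
\end{prop}

\begin{proof}
We may take $I=[1,W]$. On functions of a row of spins, let $\mathsf Z_x$ be multiplication by the $x$th spin, and let $\mathsf X_x$ reverse this spin. For $1\le k<2W$ define $\mathsf h_k$ and $t_k\in(0,1)$ by
\[
\mathsf h_{2x-1}=\mathsf X_x,\quad t_{2x-1}=e^{-2K_x},\qquad\mathsf h_{2x}=\mathsf Z_x\mathsf Z_{x+1},\quad t_{2x}=\tanh J_x .
\]
Put $\mathsf E=\prod_{k\text{ odd}}(1+t_k\mathsf h_k)$ and $\mathsf F=\prod_{k\text{ even}}(1+t_k\mathsf h_k)$. The transfer matrix $\mathsf T$ is the multiple of $\mathsf{EF}$ with top eigenvalue $1$. It is self-adjoint and positive definite for the inner product $(f,g)=f^{\top}\mathsf Fg$. Let $\psi$ be its positive eigenvector of norm $1$. Then
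\[
\langle\sigma_{x,0}\sigma_{x',y}\rangle_I=(\mathsf Z_{x'}\psi,\mathsf T^{|y|}\mathsf Z_x\psi).
\]

Define $\gamma_1=\mathsf Z_1$ and $\gamma_{k+1}=\mathsf h_k\gamma_k$, and put $\gamma(u)=\sum_ku_k\gamma_k$ for $u\in\R^{2W}$. In the sequence $\mathsf Z_1,\mathsf h_1,\mathsf h_2,\dots$ consecutive terms anticommute and all other pairs commute. So $\mathsf h_k$ anticommutes with $\gamma_k$ and $\gamma_{k+1}$, and commutes with the other $\gamma_j$. Let $\mathsf a$ be the $2W\times2W$ matrix with entries $t_k$ at $(k,k+1)$ and $(k+1,k)$ for odd $k$, and zeros elsewhere. Define $\mathsf b$ in the same way with even $k$. For $j\in\{k,k+1\}$ we have
\[
(1+t_k\mathsf h_k)(1-t_k\mathsf h_k)\gamma_j=(1+t_k\mathsf h_k)\gamma_j(1+t_k\mathsf h_k).
\]
Therefore $\mathsf E\gamma((1-\mathsf a)u)=\gamma((1+\mathsf a)u)\mathsf E$, and likewise for $\mathsf F$ and $\mathsf b$. It follows that
\[
\mathsf T\gamma(u)\psi=\gamma(\mathsf Mu)\psi,\qquad\mathsf M=(1-\mathsf a)^{-1}(1+\mathsf a)(1+\mathsf b)(1-\mathsf b)^{-1}.
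\]
Moreover,
\begin{equation}\label{cayley}
\begin{split}
1-\mathsf M&=-2(1-\mathsf a)^{-1}(\mathsf a+\mathsf b)(1-\mathsf b)^{-1},\\
1+\mathsf M&=2(1-\mathsf a)^{-1}(1+\mathsf{ab})(1-\mathsf b)^{-1}.
\end{split}
\end{equation}
The matrix $\mathsf a+\mathsf b$ is tridiagonal with zero diagonal. Its inverse has entries $(-1)^{j-i}\Phi(i,j)$ at $(2i-1,2j)$ and $(2j,2i-1)$ for $i\le j$, and zeros elsewhere. Bounding the norm of this inverse by its largest absolute row sum, we get $\|(1-\mathsf M)^{-1}\|\le C\xi_+(I)$.

The space $\{\gamma(u)\psi:u\in\R^{2W}\}$ is invariant under $\mathsf T$. The eigenvalues of $\mathsf T$ on it lie in $(0,1]$ and are eigenvalues of $\mathsf M$, so they are at most $r=e^{-c/\xi_+(I)}$. This space contains $\mathsf Z_1\psi$. By Griffiths' inequality, for $y\ge0$,
\[
\langle\sigma_{1,0}\sigma_{x,0}\rangle_I^2\,\langle\sigma_{x,0}\sigma_{x,y}\rangle_I\le\langle\sigma_{1,0}\sigma_{1,y}\rangle_I\le r^y .
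\]
Letting $y\to\infty$, we see that the spectral measure of each unit vector $\mathsf Z_x\psi$ is supported in $[0,r]$. This gives the first claim.

The sum in the second claim equals $(\mathsf Z_W\psi,\gamma(u)\psi)$ for $u=(1-\mathsf M)^{-1}(1+\mathsf M)e_1$. Since $\mathsf be_1=0$, \eqref{cayley} gives
\[
u=-(1-\mathsf b)(\mathsf a+\mathsf b)^{-1}e_1=\sum_{j=1}^W(-1)^j\Phi(1,j)(1-\mathsf b)e_{2j}.
\]
The matrix $\gamma_{2j}=\pm\mathsf X_1\cdots\mathsf X_j\mathsf Z_j$ is antisymmetric. For $j<W$, the $j$th term contributes a multiple of $\psi^\top\mathsf Z_W\mathsf F_j\gamma_{2j}\psi$, where $\mathsf F_j$ is $\mathsf F$ without its factor $1+t_{2j}\mathsf h_{2j}$. This vanishes, because $\mathsf Z_W\mathsf F_j$ is diagonal and commutes with $\gamma_{2j}$. For $j=W$ we have $\mathsf be_{2W}=0$, and $\gamma_{2W}\psi=\pm\mathsf Z_W\psi$ since $\psi$ is even. So the sum equals $\pm\Phi(1,W)$, and it is positive.
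\end{proof}

\subsection{The dual model}

Give the edge dual to $uv$ the coupling $J^*$ with $\tanh J^*=e^{-2J_{uv}}$, and write $s$ for the dual spins. The dual model is again layered. In column $x+\half$ its parameters satisfy $e^{2K^*}=\coth J_x$ and $\tanh J^*=e^{-2K_{x+1}}$. So its potential is $-V$ up to a bounded error.

For $I=[a,b]$ with $a<b$, let $\langle\cdot\rangle^*_I$ be the dual state on the infinite strip with columns $a+\half,\dots,b-\half$. Let $y_u$ be the height of a dual vertex $u$. Proposition~\ref{strip} gives
\begin{gather}
\langle s_us_v\rangle^*_I\le e^{-c|y_u-y_v|/\xi_-(I)},\label{dvert}\\
c\,e^{-(V(b)-V(a))}\le\sum_{y\in\Z}\langle s_{a+1/2,\,1/2}\;s_{b-1/2,\,y+1/2}\rangle^*_I\le Ce^{-(V(b)-V(a))}.\label{dsum}
\end{gather}
Let $q(I)$ be the term $y=0$ in \eqref{dsum}. It is the largest term, by the Messager--Miracle-Sol\'e inequality. We have $\xi_-(I)\le2|I|e^{B|I|}$, and the sum is at least $ce^{-B|I|}$. Thus by \eqref{dvert}, for large $C$, the terms with $|y|>C|I|\xi_-(I)$ make up at most half of the sum. Consequently
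\begin{equation}\label{qlow}
q(I)\ge\frac{c\,e^{-(V(b)-V(a))}}{|I|\,\xi_-(I)}\ge|I|^{-C}e^{-R(I)}.
\end{equation}

\subsection{A Poincar\'e inequality for Markov chains}

The \emph{cross ratio} of a positive function $t$ of two variables is the maximum of
\[
\frac{t(x,y)\,t(x',y')}{t(x,y')\,t(x',y)} .
\]
It does not change when $t$ is multiplied by positive functions of one variable. To get exact exponents we need a bound that is linear in the cross ratio and only logarithmic in the length of the chain.

\begin{prop}\label{chain}
Let $\nu(x_1,\dots,x_n)\propto\prod_ku_k(x_k)\prod_{k<n}t_k(x_k,x_{k+1})$ be a positive probability on a product of finite sets. Suppose that each $t_k$ has cross ratio at most $\Theta\ge1$. Then for every function $F$,
\[
\Var_\nu F\le4\Theta\log_2(2n)\sum_{k=1}^n\nu[\Var_kF].
\]
\end{prop}

\begin{proof}
It suffices to show that for every $m$,
\begin{equation}\label{mid}
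\Var_\nu\big(\nu[F\mid x_m]\big)\le4\Theta\sum_k\nu[\Var_kF].
\end{equation}
Indeed, given the middle coordinate, the two halves are independent chains of the same form and of length at most $n/2$. Tensorization and induction then give the proposition.

Under $\nu$ the coordinates form a Markov chain. Its kernel $p_k$ from $k$ to $k+1$ has cross ratio at most $\Theta$. With $\beta_k(x,y)=\min_zp_k(x,z)/p_k(y,z)\in(0,1]$, we therefore have
\begin{equation}\label{minor}
\beta_k(x,y)\,p_k(y,\cdot)\le p_k(x,\cdot)\le\Theta\,\beta_k(x,y)\,p_k(y,\cdot).
\end{equation}

We couple two samples $X,Y$ of $\nu$. Take $X_m$ and $Y_m$ independent, and given these, construct the two sides of $m$ independently. To the right, first sample $Y$ with the kernels $p_k$. Then, for $k=m,m+1,\dots$, put $\beta_k=\beta_k(X_k,Y_k)$, with $\beta_n=1$. With probability $\beta_k$, stop, set $\tau=k$, and set $X_j=Y_j$ for all $j>k$. Otherwise draw $X_{k+1}$ from the law $(p_k(X_k,\cdot)-\beta_kp_k(Y_k,\cdot))/(1-\beta_k)$ and go on. All these choices use fresh randomness. To the left, do the same with the backward kernels and with the roles of $X$ and $Y$ exchanged, and call the stopping index $\tau'$. Both $X$ and $Y$ have law $\nu$. Write $E$ for expectation in this coupling. By Jensen's inequality given $(X_m,Y_m)$,
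\begin{equation}\label{jensen}
2\Var_\nu\big(\nu[F\mid x_m]\big)\le E\big[(F(X)-F(Y))^2\big].
\end{equation}

Let $Z^k=(Y_1,\dots,Y_k,X_{k+1},\dots,X_n)$. Put $g_k=|F-\nu[F\mid x_j,\,j\ne k]|$, $g_0=g_{n+1}=0$, and $G_k=g_k+g_{k+1}$. The vectors $Z^{k-1}$ and $Z^k$ can differ only in coordinate $k$, and only if $\tau'\le k\le\tau$. Hence
\begin{equation}\label{twosums}
|F(X)-F(Y)|\le\sum_{k=m}^{\tau}G_k(Z^k)+\sum_{k=\tau'-1}^{m-1}G_k(Z^k).
\end{equation}
For $m\le k\le\tau$ let $w_k=\prod_{m\le j<k}(1-\beta_j)$. Then $\sum_{k=m}^\tau\beta_kw_k\le1$. Also, $E[{\bf1}\{\tau\ge k\}/w_k\mid Y]\le1$, by induction on $k$.

Condition on the left side, on $(X_j,Y_j)_{m\le j\le k}$, and on $\tau\ge k$. Then $(X_j)_{j>k}$ is the chain started from $X_k$. By \eqref{minor}, the conditional expectation of $G_k(Z^k)^2$ is at most $\Theta\beta_k\,\nu[G_k^2\mid x_j=Y_j,\ j\le k]$. The Cauchy--Schwarz inequality now gives
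\[
E\Big[\Big(\sum_{k=m}^\tau G_k(Z^k)\Big)^2\Big]\le\sum_{k=m}^nE\Big[\frac{{\bf1}\{\tau\ge k\}\,G_k(Z^k)^2}{\beta_kw_k}\Big]\le\Theta\sum_{k=m}^n\nu[G_k^2].
\]
The second sum in \eqref{twosums} is the mirror image of the first. So the right side of \eqref{jensen} is at most $2\Theta\sum_{k=0}^n\nu[G_k^2]\le8\Theta\sum_k\nu[\Var_kF]$. This proves \eqref{mid}.
\end{proof}

We apply this to a rectangle $\Lambda$ with $n$ marked rows. These rows cut $\Lambda$ into slabs, which may be empty. Let $U_k$ be the $k$th marked row together with the two slabs next to it. The law of the marked rows has the form in Proposition~\ref{chain}, where $t_k$ is the partition function of a slab as a function of the two rows bounding it. By Jensen's inequality, $\nu[\Var_k\bar f]\le\mu[\Var_{U_k}f]$. Suppose that $\Theta$ bounds the cross ratios for all fields. Then \eqref{block} and \eqref{total} give
\begin{equation}\label{slice}
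T^*(\Lambda)\le C\,\Theta\ln(2n)\max_kT^*(U_k).
\end{equation}
The same holds for marked columns. Marking every line in one direction, and then every site of a line, we obtain for a rectangle with sides $w$ and $m$, in either orientation,
\begin{equation}\label{thin}
T^*(\Lambda)\le e^{Cw}\ln(2m).
\end{equation}

The next proposition reduces cross ratios in any field to a ratio in zero field.

\begin{prop}\label{cross}
Let $U,U'$ be disjoint nonempty sets of sites in a finite ferromagnet. Put $t^h(z,z')=\mu^h[\sigma_U=z,\ \sigma_{U'}=z']$. For every $h$, the cross ratio of $t^h$ is at most $\big(t^0(+,+)/t^0(+,-)\big)^2$.
\end{prop}

\begin{proof}
Let $\ell=\ln t^h$ and $d(z')=\ell(+,z')-\ell(-,z')$. By the FKG inequality, the conditional odds of a spin increase with the conditioning. Thus $\ell(z,z_1')-\ell(z,z_2')$ is nondecreasing in $z$ when $z_1'\ge z_2'$, and its oscillation in $z$ is then $d(z_1')-d(z_2')$. For general $z_1',z_2'$, compare both with $-$, or both with $+$. This bounds the oscillation by $d(z_1')+d(z_2')-2d(-)$, and also by $2d(+)-d(z_1')-d(z_2')$. It is therefore at most their average, $\Delta_h=d(+)-d(-)$. So the cross ratio is at most $e^{\Delta_h}$.

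Contract $U$ and $U'$ to single spins $u$ and $u'$. Their joint law is that of two spins with coupling $\Delta_h/4$ and some fields. Add fields at $u$ and $u'$ that cancel these. The covariance becomes $\tanh(\Delta_h/4)$, and \eqref{dss} bounds it by $\tanh(\Delta_0/4)$. Hence $\Delta_h\le\Delta_0=2\ln(t^0(+,+)/t^0(+,-))$.
\end{proof}

\subsection{Upper bounds on the relaxation time}

The first bound holds in every field and pays for two interfaces.

\begin{prop}\label{rows}
For every $w\ge1$ there is a constant $C(w)$ such that, for all $I\subset[1,L]$,
\[
T^*(I)\le C(w)(\ln L)^2e^{2H_w(I)} .
\]
\end{prop}

\begin{proof}
For odd $m$, define $q_m(I')$ as $q(I')$, but with the dual strip cut down to its $m$ central rows. Then $q_m(I')$ increases to $q(I')$. The limit is positive, and it is continuous in the couplings by the Perron--Frobenius theorem. By Dini's theorem there is $m=m(w,\delta)$ such that $q_m(I')\ge q(I')/2$ whenever $2\le|I'|\le w+1$.

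If $L<m$ or $|I|=1$, use \eqref{thin}. Otherwise mark the rows $m,2m,\dots$ of $I\times[1,L]$. Let $Z^{++}$ and $Z^{+-}$ be the partition functions of a slab in zero field, with the indicated constant spins on the two marked rows bounding it. By Proposition~\ref{cross}, \eqref{slice} holds with $\Theta=(Z^{++}/Z^{+-})^2$.

The dual graph of the slab has $m$ rows of faces, and two more vertices $l,r$ for the left and right sides. By Kramers--Wannier duality, $Z^{+-}/Z^{++}=\langle s_ls_r\rangle$ in this graph. Let $x_0,\dots,x_N$ be the partition defining $H_w(I)$. Go from $l$ to $r$ along the middle dual row, alternately crossing one column $x_j$ and traversing one part $I_j$. Griffiths' inequalities and \eqref{qlow} give
\[
\langle s_ls_r\rangle\ge\prod_{j=0}^Ne^{-2K_{x_j}}\prod_{j=1}^Nq_m(I_j)\ge e^{-H_w(I)},
\]
if $C_0$ is large in terms of $\delta$. Finally, each $U_k$ has height less than $2m$, so $T^*(U_k)\le e^{Cm}\ln(2L)$ by \eqref{thin}.
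\end{proof}

We next compare the gradients of $\bar f$ with those of $f$, with no loss from the number of marked sites.

\begin{prop}\label{grad}
Let $\mu=\mu^0_\Lambda$, $\M\subset\Lambda$ and $\bar f=\mu[f\mid\sigma_\M]$. Then
\[
\sum_{v\in\M}\mu[(\nabla_v\bar f)^2]\le C\,T^*(\Lambda\setminus\M)^2\,\Ed(f).
\]
\end{prop}

\begin{proof}
Write $T^*=T^*(\Lambda\setminus\M)$. Fix $\sigma_\M=z$, and let $\nu$ be the conditional law of the other spins. For $v\in\M$, their conditional law given $z^v$ has a density $\varphi_v\le C$ with respect to $\nu$. This density depends only on the neighbours of $v$. We have
\[
\nabla_v\bar f(z)=\nu[\varphi_v\nabla_vf]+\alpha_v,\qquad\alpha_v=\Cov_\nu(f,\varphi_v).
\]
The square of the first term has mean at most $C\mu[(\nabla_vf)^2]\le C\mu[\Var_vf]$. Each spin appears in at most four of the $\varphi_v$, so the Poincar\'e inequality for $\nu$ gives $\Var_\nu(\sum_v\alpha_v\varphi_v)\le CT^*\sum_v\alpha_v^2$. Since $\sum_v\alpha_v^2=\Cov_\nu(f,\sum_v\alpha_v\varphi_v)$, the Cauchy--Schwarz inequality yields $\sum_v\alpha_v^2\le CT^*\Var_\nu f$. Average over $z$ and apply \eqref{block}.
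\end{proof}

In zero field it is enough to pay for one interface. The proof uses canonical paths. They were used to bound an inverse spectral gap by a rise of the potential in \cite[Proposition~2.2]{GMPV}, for tied random walks in a random environment; see also \cite{M} for their use in the Ising model. Here the paths move only the spins of a few marked columns, and the interface fluctuates freely in between.

\begin{prop}\label{flip}
For every partition $\Pi$ of $I$ with parts $I_1,\dots,I_N$, $N\ge1$,
\[
T(I)\le L\,e^{H(\Pi)}\max_jT^*(I_j)^2 .
\]
\end{prop}

\begin{proof}
We may restrict to odd functions $f$, by an argument of Nacu~\cite{N}. Increasing functions span the whole space, so one of them has a nonzero projection on the eigenspace of the spectral gap $\lambda$. The semigroup $P_t$ preserves monotonicity, and the projection of a function $g$ is $\lim_{t\to\infty}e^{\lambda t}(P_tg-\mu[g])$. So there is a nonconstant increasing eigenfunction. Its odd part is a nonzero eigenfunction for $\lambda$.

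Mark the columns $x_0,\dots,x_N$, and let $\bar\mu$ be the law of the marked spins. Given $z$ and $1\le y<L$, let $z'$ be obtained by reversing all marked spins in the rows $1,\dots,y$. We claim that
\begin{equation}\label{onewall}
\bar\mu(z')\ge e^{-CN}\prod_{j=1}^Nq(I_j)\cdot\bar\mu(z).
\end{equation}
Let $G_j$ be the dual strip of $I_j$, with all vertices of height at most $\half$ contracted to one vertex, and all those of height at least $L+\half$ contracted to another. Encode the spins between columns $x_{j-1}$ and $x_j$ by the edges of $G_j$ that separate opposite spins. Given $z$, this is a bijection onto the subgraphs of $G_j$ with a certain set $S_j(z)$ of vertices of odd degree. A face belongs to $S_j(z)$ when it borders an odd number of marked vertical edges with opposite spins. The bottom vertex belongs to $S_j(z)$ when $z_{x_{j-1},1}\ne z_{x_j,1}$, and similarly for the top vertex. By the high temperature expansion on $G_j$,
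\[
\bar\mu(z)\propto\exp\Big(\sum_{j=0}^N\sum_{i=1}^{L-1}K_{x_j}z_{x_j,i}z_{x_j,i+1}\Big)\prod_{j=1}^N\langle s_{S_j(z)}\rangle_{G_j}.
\]
Passing from $z$ to $z'$ changes the exponent by at most $CN$. It multiplies $s_{S_j(z)}$ by $s_us_v$, where $u=(x_{j-1}+\half,y+\half)$ and $v=(x_j-\half,y+\half)$. By Griffiths' inequalities, the $j$th factor is multiplied by at least $\langle s_us_v\rangle_{G_j}\ge q(I_j)$. This proves \eqref{onewall}.

List the $n=(N+1)L$ marked sites $v_1,\dots,v_n$ row by row from the bottom. Let $z^{(k)}$ be $z$ with the first $k$ of them reversed. Reversing one spin changes $\bar\mu$ by a bounded factor, so \eqref{onewall} holds for every $z^{(k)}$, with a larger $C$. The map $z\mapsto z^{(k)}$ is a bijection, and $\bar f$ is odd. Therefore
\begin{align*}
\Var_\mu\bar f&=\frac14\sum_z\bar\mu(z)\big(\bar f(z)-\bar f(-z)\big)^2\le n\sum_{k=1}^n\sum_z\bar\mu(z)\big(\nabla_{v_k}\bar f(z^{(k-1)})\big)^2\\
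&\le Le^{CN}\prod_{j=1}^Nq(I_j)^{-1}\sum_{v\in\M}\mu[(\nabla_v\bar f)^2].
\end{align*}
For large $C_0$, the result follows from \eqref{qlow}, Proposition~\ref{grad} and \eqref{total}.
\end{proof}

Now we cut the box at the falls of the potential. A family of \emph{separators of depth $g$} is a sequence of intervals $S_1<\dots<S_{n-1}$ in $[2,L-1]$, with at least one site between any two, such that $V(a)-V(b)\ge g$ for each $S_k=[a,b]$. The $n$ components of the rest of $[1,L]$ are the \emph{cores}. The \emph{piece} $P_k$ is the $k$th core together with the separators next to it.

\begin{prop}\label{split}
For every nonempty family of separators of depth $g$,
\[
T_L\le C\exp(CLe^{-g})\,\ln L\cdot\max_kT^*(S_k)^2\cdot\max_kT(P_k).
\]
\end{prop}

\begin{proof}
For $S_k=[a,b]$ and $\eta,\eta'\in[-1,1]^L$, let $t_k(\eta,\eta')$ be the partition function of $S_k\times[1,L]$ with field $J_{a-1}\eta$ on column $a$ and field $J_b\eta'$ on column $b$. The mixed derivatives of $\ln t_k$ are covariances. By \eqref{dss} and Griffiths' inequality,
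\[
0\le\frac{\partial^2\ln t_k}{\partial\eta_y\,\partial\eta'_{y'}}\le C\langle\sigma_{a,y}\sigma_{b,y'}\rangle_{S_k}.
\]
By Proposition~\ref{strip}, the sum of the right side over $y,y'$ is at most $CLe^{-g}$. So $t_k$ has cross ratio at most $\Theta=\exp(CLe^{-g})$ on $[-1,1]^L\times[-1,1]^L$.

Mark all the columns of the cores, and apply Proposition~\ref{chain} to $\bar f$, with one coordinate for each core. Let $\nu_k$ be the conditional law of the $k$th core given the other cores. Let $\nu_k'$ be its law under $\mu^0_{P_k\times[1,L]}$. We pass from $\nu_k$ to $\nu_k'$ by replacing the first argument of $t_{k-1}$ and the second argument of $t_k$ by $0$, when these factors are present. Hence $\Theta^{-2}\le\nu_k/\nu_k'\le\Theta^2$. With the other cores fixed,
\[
\Var_{\nu_k}\bar f\le\Theta^2\Var_{\nu_k'}\bar f\le\Theta^4\,T(P_k)\sum_v\nu_k[(\nabla_v\bar f)^2],
\]
where $v$ runs over the sites in the columns of the $k$th core. Thus
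\[
\Var_\mu\bar f\le C\Theta^5\ln L\cdot\max_kT(P_k)\sum_{v\in\M}\mu[(\nabla_v\bar f)^2].
\]
Proposition~\ref{grad} and \eqref{total} complete the proof.
\end{proof}

\subsection{Lower bound on the relaxation time}

\begin{prop}\label{lower}
There is a constant $C_1$ with the following property. Let $I=[a,b]\subset[1,L]$ with $a<b$, let $m,n$ be positive integers with $mn\le L$, and put
\[
p=C_1\Big(me^{-(V(b)-V(a))}+|I|^2e^{-m/(C_1\xi_-(I))}\Big).
\]
If $np\le\half$, then $T_L\ge n/(2pm|I|)$.
\end{prop}

\begin{proof}
Let $\mu=\mu^0_{\Lambda_L}$. For large $C_1$ the hypothesis forces $m\ge3$. Given a site $v$, call an edge \emph{$v$-open} if it does not contain $v$ and its endpoints have equal spins. Let $Q\subset\Lambda_L$ be a rectangle with columns $I$ and height $m'\ge3$. We claim that
\begin{align}
\mu[Q\text{ has no $v$-open vertical crossing}]&\le Cm'e^{-(V(b)-V(a))},\label{nov}\\
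\mu[Q\text{ has no $v$-open horizontal crossing}]&\le C|I|^2e^{-cm'/\xi_-(I)}.\label{noh}
\end{align}
Let $G'$ be the dual graph induced by the faces inside $Q$. Call a dual edge \emph{blocking} if it crosses an edge that is not $v$-open. By planar duality, the event in \eqref{nov} gives a blocking path in $G'$ from its left column to its right column. The event in \eqref{noh} gives one from its bottom row to its top row.

The dual edges that separate opposite spins have the same law as the edges with odd value in a sourceless current on the planar dual of $\Lambda_L$. Indeed, both are even subgraphs with weight $\prod\tanh J^*$. On the at most four dual edges around $v$, replace any value $0$ of the current by $2$. This map is at most $16$-to-one, and it changes weights by a bounded factor. Afterwards the current is positive on all blocking edges. By \eqref{switch}, two vertices $u,u'$ are joined by a blocking path in $G'$ with probability at most $C\langle s_us_{u'}\rangle_{G'}\le C\langle s_us_{u'}\rangle^*_I$. Summing over $u,u'$ and using \eqref{dsum} and \eqref{dvert} proves the claim.

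For $1\le k\le n$ let $Q_k=I\times[(k-1)m+1,km]$. Let $A_k^\pm$ be the event that $Q_k$ has a horizontal crossing of spins $\pm1$. Define
\[
f_k={\bf1}_{A_k^+}-{\bf1}_{A_k^-},\qquad f=\sum_{k=1}^nf_k .
\]
With probability at least $1-np$, the rectangle $\bigcup_kQ_k$ has a vertical crossing of constant sign, and every $Q_k$ has a horizontal one. Horizontal and vertical crossings intersect, so $|f|=n$ on this event. Since $f$ is odd, $\Var_\mu f\ge n^2/2$.

Reversing the spin at $v\in Q_k$ can affect only $f_k$. It does not affect $f_k$ if $Q_k$ has $v$-open crossings in both directions. Hence $\mu[\Var_vf]\le p$, and $\Ed(f)\le nm|I|p$.
\end{proof}

\section{Case $\E[\ln\rho_0]=0$}

From now on constants may depend on $\P$, and we put $\Gamma=\lceil\ln L\rceil$. The events used for the upper bounds in this section and the next depend on $L$ only through $\Gamma$. So we may apply the Borel--Cantelli lemma along $\Gamma$.

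Fix $\eps\in(0,1/10)$. We will choose a large integer $A$, and then a large integer $w$. Put
\[
\ell=A\Gamma^2,\qquad G=\Gamma+2B,\qquad N_0=\lfloor\eps\Gamma/\ln(1/\eps)\rfloor .
\]
The \emph{blocks} are the intervals $[j\ell+1,(j+1)\ell+1]$, $j\ge0$. A block $I$ is \emph{shallow} if $D(I)<G$.

\begin{df}\label{good}
The environment is $\Gamma$-good if the following hold inside $[1,e^\Gamma]$:
\begin{itemize}
\item[(G1)] there are no $N_0$ consecutive shallow blocks;
\item[(G2)] across any run of consecutive shallow blocks, $V$ increases by at most $(1+5\eps)\Gamma^2$;
\item[(G3)] $H_w(I)\le\eps\Gamma^2$ for every interval $I$ with $|I|\le\ell+1$.
\end{itemize}
Let $\Omega_\Gamma$ be the set of $\Gamma$-good environments.
\end{df}

\subsection{Upper bound on $\P[\Omega_\Gamma^c]$}

By the central limit theorem, $V$ decreases by at least $G$ in $\Gamma^2$ steps with probability at least $c$, for large $\Gamma$. So a block is shallow with probability at most $e^{-cA}$. The increments in different blocks are independent. Hence (G1) fails with probability at most $e^{\Gamma-cAN_0}$. We fix $A$ so that this is at most $e^{-\Gamma}$ for large $\Gamma$.

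For (G2) we use a discrete version of the Az\'ema--Yor martingale~\cite{AY}. Put $\theta=(1-\eps)/G$ and $\lambda=B^{-1}\ln(1+\theta B)$. By convexity, $e^{\lambda u}\le1+\theta u$ for $0\le u\le B$. Let $\bar V(x)=\max_{0\le i\le x}V(i)$ and
\[
F_x=e^{\lambda\bar V(x)}\big(1-\theta(\bar V(x)-V(x))\big).
\]
Whether or not $V(x+1)$ exceeds $\bar V(x)$, we have
\[
F_{x+1}\le e^{\lambda\bar V(x)}\big(1-\theta(\bar V(x)-V(x+1))\big).
\]
So $F$ is a supermartingale with $F_0=1$. Stop it when $\bar V-V$ first reaches $[G,\infty)$. For large $\Gamma$ we have $\theta(G+B)\le1$, so the stopped process is nonnegative. If $D([0,\ell])<G$, it has not been stopped by time $\ell$, and $F_\ell\ge\eps e^{\lambda V(\ell)}$. Therefore
\[
\E\big[e^{\lambda V(\ell)};\ D([0,\ell])<G\big]\le1/\eps .
\]
Consider $N\le N_0$ given consecutive blocks. The probability that they are all shallow, and that $V$ increases across them by more than $(1+5\eps)\Gamma^2$, is at most
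\[
\eps^{-N_0}e^{-\lambda(1+5\eps)\Gamma^2}\le e^{\eps\Gamma}e^{-(1+3\eps)\Gamma}
\]
for large $\Gamma$, since $\lambda\Gamma\to1-\eps$. There are at most $\Gamma e^\Gamma$ such runs. Thus (G1) holds and (G2) fails with probability at most $\Gamma e^{-2\eps\Gamma}$.

For (G3), note that $H_w(I)$ is a sum of at most $\ell/w+1$ independent terms in $[0,Cw]$. By Doob's inequality each has mean at most $C\sqrt w$. Fix $w$ so that the mean of the sum is at most $\eps\Gamma^2/2$ for large $\Gamma$. By Hoeffding's inequality and a union bound, (G3) fails with probability at most $e^{2\Gamma-c'\Gamma^2}$, where $c'>0$ depends on $\eps$, $A$ and $w$.

So $\sum_\Gamma\P[\Omega_\Gamma^c]<\infty$, and $\P$-a.s.\ the environment is $\Gamma$-good for all large $\Gamma$.

\subsection{Upper bound on $T_L$ for $\omega\in\Omega_\Gamma$}

Each block in $[1,L]$ that is not shallow contains points $i<j$ with $V(i)-V(j)\ge G$. Choose one such pair in each of these blocks. The intervals $[i+1,j-1]$ form a family of separators of depth $\Gamma$, which is nonempty for large $L$ by (G1). By (G3) and Proposition~\ref{rows}, for large $L$,
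\begin{equation}\label{small}
T^*(I)\le e^{3\eps\Gamma^2}\qquad\text{for all }I\subset[1,L]\text{ with }|I|\le\ell+1 .
\end{equation}
In particular this holds for the separators.

Let $\Pi$ be the partition of a piece $P_k$ by the endpoints of the blocks. It consists of a run of at most $N_0$ shallow blocks and at most two further parts. Each further part $I$ has $R(I)\le H_w(I)\le\eps\Gamma^2$. By (G2),
\[
H(\Pi)\le(1+5\eps)\Gamma^2+N_0G+2\eps\Gamma^2+(N_0+2)C_0\ln(\ell+1)\le(1+9\eps)\Gamma^2 .
\]
Proposition~\ref{flip} and \eqref{small} give $T(P_k)\le Le^{(1+15\eps)\Gamma^2}$. Since $Le^{-\Gamma}\le1$, Proposition~\ref{split} gives $T_L\le e^{(1+22\eps)\Gamma^2}$ for large $L$. As $\eps$ is arbitrary, this proves the upper bound in Theorem~\ref{main}(a).

\subsection{Lower bound on $T_L$}

Fix $\eps\in(0,1/10)$, and put $g=(1-\eps)\ln L$ and $d=\eps\ln L$. Follow $V$ from a given site in stages. A stage ends when $V$ has risen by at least $d$, or fallen by at least $g-2d$, from its value at the start of the stage. In the first case we call it a success. By optional stopping, a stage is a success with probability at least
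\[
\frac{g-2d}{g-d+B}\ge\exp\Big(-\frac{\eps}{1-3\eps}\Big)
\]
for large $L$. So the first $k=\lfloor(1-4\eps)\eps^{-1}\ln L\rfloor$ stages are all successes with probability at least $L^{-1+\eps}$. Each success ends at a running maximum. Thus the interval $I=[a,b]$ covered by these $k$ successes satisfies
\begin{equation}\label{trap}
V(b)-V(a)\ge(1-5\eps)(\ln L)^2,\qquad D(I)<g .
\end{equation}
As in the estimate for (G1), the probability that $V$ has no fall of size $g$ in $\lfloor(\ln L)^4\rfloor$ steps is at most $e^{-c(\ln L)^2}$. So a given stretch of that many steps contains an interval with \eqref{trap} with probability at least $L^{-1+\eps}/2$. There are $L^{1-o(1)}$ disjoint stretches in $[1,L]$. By independence and the Borel--Cantelli lemma, $\P$-a.s.\ one of them contains such an interval for all large $L$.

For this interval $\xi_-(I)\le2|I|L^{1-\eps}$. Apply Proposition~\ref{lower} with $n=1$ and $m=L$. Then $p\le e^{-(1-6\eps)(\ln L)^2}$, and so $T_L\ge e^{(1-7\eps)(\ln L)^2}$ for large $L$. This completes the proof of Theorem~\ref{main}(a).

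\section{Case $\E[\ln\rho_0]<0$}

\subsection{Upper bound on $T_L$}

Since $\E[\rho_0^\kappa]=1$, \eqref{defR} gives $\E[e^{\kappa R(I)}]\le|I|^2$. By independence of the parts,
\[
\E[e^{\kappa H_w(I)}]\le(w+1)^{(2+\kappa C_0)(|I|/w+1)} .
\]
Fix $\eps>0$. It follows that for every $A>0$ there is $w=w(A,\eps)$ such that, for large $\Gamma$,
\begin{equation}\label{Htail}
\P[H_w(I)>t]\le e^{\eps\Gamma-\kappa t}\qquad\text{if }|I|\le A\Gamma,\ t>0 .
\end{equation}

Cut $[1,\infty)$ into disjoint cells of $\lceil2\Gamma/|\E[\ln\rho_0]|\rceil$ sites. Let $w_1$ be such that \eqref{Htail} holds for intervals of this size. The interior of a cell is the cell without its endpoints. Call a cell \emph{regular} if its interior $S=[a,b]$ satisfies
\[
V(a)-V(b)\ge\Gamma,\qquad H_{w_1}(S)\le2\eps\Gamma/\kappa .
\]
By Hoeffding's inequality and \eqref{Htail}, a cell is irregular with probability at most $e^{-c'\Gamma}$, where $c'=c'(\eps)>0$. So with probability at least $1-e^{-\Gamma}$, there are no $\lceil2/c'\rceil$ consecutive irregular cells in $[1,e^\Gamma]$.

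Take the interiors of the regular cells in $[1,L]$ as separators of depth $\Gamma$. Then $\P$-a.s., for large $L$, all pieces have at most $A\Gamma$ sites, with $A=A(\eps)$. By Proposition~\ref{rows}, $T^*(S_k)\le L^{4\eps/\kappa+o(1)}$.

Now let $w_2=w(A,\eps)$. By \eqref{Htail}, with probability at least $1-A\Gamma e^{-\eps\Gamma}$, every interval $I\subset[1,e^\Gamma]$ with $|I|\le A\Gamma$ has $H_{w_2}(I)\le(1+2\eps)\Gamma/\kappa$. Thus $\P$-a.s.\ this holds for all pieces when $L$ is large. We bound $T(P_k)$ in two ways: by Proposition~\ref{rows}, and by Proposition~\ref{flip} with \eqref{thin} for the parts. This gives
\[
T(P_k)\le L^{o(1)}\min\big(L^{2(1+2\eps)/\kappa},\ L^{1+(1+2\eps)/\kappa}\big).
\]
Apply Proposition~\ref{split} and let $\eps\to0$ to obtain the upper bound in Theorem~\ref{main}(b).

\subsection{Lower bound on $T_L$}

Fix $r\in(0,1/\kappa)$, and $\eps>0$ with $\kappa(r+\eps)<1$ and $7\eps<\min(r,1)$. Tilt the law of each $\rho_x$ by the density $\rho_x^\kappa$. The steps of $V$ then have mean $v=\E[\rho_0^\kappa\ln\rho_0]>0$. Let $\ell=\lceil rv^{-1}\ln L\rceil$. Under the tilted law, the event
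\[
|V(x)-vx|\le\eps\ln L\qquad\text{for all }0\le x\le\ell
\]
has probability tending to $1$. The tilted law of these $\ell$ steps has density $e^{\kappa V(\ell)}$, so the event has $\P$-probability at least $cL^{-\kappa(r+\eps)}$. There are $L^{1-o(1)}$ disjoint translates of $[0,\ell]$ in $[1,L]$. Hence $\P$-a.s., for all large $L$, there is $I=[a,a+\ell]\subset[1,L]$ with
\[
V(a+\ell)-V(a)\ge(r-\eps)\ln L,\qquad D(I)\le2\eps\ln L .
\]
In particular $\xi_-(I)\le L^{3\eps}$.

Take $m=\lceil L^{4\eps}\rceil$ and $n=\lfloor L^{\min(r,1)-7\eps}\rfloor$ in Proposition~\ref{lower}. For large $L$ we have $mn\le L$, $p\le L^{-r+6\eps}$ and $np\le\half$. Therefore $T_L\ge L^{r+\min(r,1)-18\eps}$. Letting $\eps\to0$ and then $r\to1/\kappa$ completes the proof of Theorem~\ref{main}(b).

\section{Case $\E[\ln\rho_0]>0$}

Here $v=\E[\ln\rho_0]>0$, and $(e^{-\kappa V(x)})_{x\ge0}$ is a martingale. Define $g$ and $b_L$ by
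\[
e^g=\Big(\frac L{\ln L}\Big)^{1/(1+\kappa)},\qquad b_L=Le^{-g}=e^{\kappa g}\ln L .
\]
Then $b_L$ is the denominator in Theorem~\ref{main}(c).

\subsection{Upper bound on $T_L$}

Let $\tau$ be the first $x\ge1$ with $V(x)>0$ or $V(x)\le-g$. By optional stopping,
\[
1=\E[e^{-\kappa V(\tau)}]\le e^{\kappa(g+B)}\,\P[V(\tau)\le-g]+1-\E[1-\rho_0^{-\kappa};\ \rho_0>1].
\]
So each excursion of $V$ between successive strict records contains a fall of size $g$ with probability at least $ce^{-\kappa g}$. These excursions are i.i.d. If $V(\ell)\ge v\ell/2$, at least $v\ell/(2B)$ of them are completed by time $\ell$. With Hoeffding's inequality we get
\[
\P\big[D([0,\ell])<g\big]\le e^{-c\ell}+\exp(-c\ell e^{-\kappa g}).
\]
For $\ell=\lceil Ab_L\rceil$ with a large constant $A$, this is at most $L^{-3}$.

Cut $[1,L]$ into cells of $\ell+3$ sites and a shorter remainder. Then $\P$-a.s., for large $L$, the interior of each cell contains an interval $[a,b]$ with $V(a)-V(b)\ge g$. Choose one in each cell as a separator. All pieces have at most $Cb_L$ sites. By \eqref{thin}, $T^*(S_k)$ and $T(P_k)$ are at most $e^{Cb_L}$. Since $Le^{-g}=b_L$, Proposition~\ref{split} gives $T_L\le e^{Cb_L}$.

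\subsection{Lower bound on $T_L$}

We need the upper bound in Kesten's tail estimate~\cite{Ke} for $Y=\sum_{j\ge0}e^{-V(j)}$, namely
\begin{equation}\label{kesten}
\P[Y>t]\le Ct^{-\kappa}.
\end{equation}
We include a proof, since $\ln\rho_0$ may have a lattice distribution. For $k\in\Z$, let $N_k$ be the number of $j\ge0$ with $-V(j)\in[k,k+1)$. By the maximal inequality, $\P[\sup_j(-V(j))\ge k]\le e^{-\kappa k}$. The strong Markov property and Hoeffding's inequality then give $\P[N_k>s]\le Ce^{-\kappa k-cs}$ for $s\ge0$. Let $u$ be an integer. If $N_k=0$ for $k>u$ and $N_k\le e^{(u-k)/2}$ for $k\le u$, then $Y\le Ce^u$. These conditions fail with probability at most
\[
e^{-\kappa u}+C\sum_{i\ge0}e^{-\kappa(u-i)}\exp(-ce^{i/2})\le Ce^{-\kappa u}.
\]
This proves \eqref{kesten}.

Let $\ell=\lfloor\alpha b_L\rfloor$, with $\alpha>0$ to be chosen, and let $I=[a,a+\ell]$. Consider the event that $V(a+\ell)-V(a)\ge v\ell/2$ and that each of the $2(\ell+1)$ sums in the definition of $\xi_-(I)$ is at most $e^g$. Each sum is stochastically dominated by $Y$, and each condition is increasing in the independent variables $\rho_x$. By Harris' inequality and \eqref{kesten}, for large $L$ the event has probability at least
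\[
\half\big(1-Ce^{-\kappa g}\big)^{2(\ell+1)}\ge\half L^{-C\alpha}.
\]
Choose $\alpha$ so that the last exponent satisfies $C\alpha<1/(1+\kappa)$. There are $L^{1/(1+\kappa)-o(1)}$ disjoint intervals of this length in $[1,L]$. So $\P$-a.s., for all large $L$, the event occurs for one of them.

For this interval $\xi_-(I)\le2e^g$. Apply Proposition~\ref{lower} with $n=1$ and $m=L$. We have
\[
p\le C_1\big(Le^{-v\ell/2}+L^2e^{-b_L/(2C_1)}\big)\le e^{-cb_L}.
\]
Hence $\ln T_L\ge cb_L$ for large $L$, and the proof of Theorem~\ref{main} is complete.

\end{document}
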